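# Almost complex structures on Banach manifolds beyond the real analytic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth torsion-free almost complex structures are integrable on all manifolds modelled on complemented subspaces of $L^1$ spaces. On infinite-dimensional Hilbert spaces, on $L^p$ for $1<p\le\infty$ and on $c_0$, we construct torsion-free structures that are nowhere integrable. These can be chosen in any Denjoy–Carleman class larger than the real analytic one. In particular, the smooth $\bar\partial$-equation is not locally solvable in Hilbert space.

## 1. Introduction

In this paper we determine, for the classical Banach spaces, how much regularity the Newlander–Nirenberg theorem [NN57] requires in infinite dimensions. Beltiţă [Be05, Theorem 7] proved that a *real analytic* torsion-free almost complex structure on a Banach manifold is integrable (see also [Tu05]). We prove the following.

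- If the model space is complemented in an $L^1$ space, then analyticity can be dropped: smoothness suffices (Theorem 9).
- On an infinite-dimensional Hilbert space, and on many other spaces, analyticity cannot be replaced by any larger Denjoy–Carleman class, not even a quasi-analytic one (Theorem 13).

Thus the smooth Newlander–Nirenberg theorem holds on an infinite-dimensional $L^p$ space if and only if $p=1$ (Corollary 14).

The closest earlier results concern the linear equation $\bar\partial u=f$. Lempert [Le99] solved it for Lipschitz $(0,1)$-forms on balls of $\ell^1$, and Defant and Zerhusen [DZ08] treated local solvability on $\mathcal L_1$-spaces. In the other direction, Coeuré found a non-solvable equation of class $\mathcal C^1$ on $\ell^2$ (see [Ma84]), and Lempert found one of class $\mathcal C^{p-1}$ on $\ell^p$ for integers $p\ge2$. Patyi [Pa00] combined these examples into a smooth one on a sum of spaces $\ell^p_{n(p)}$ with $p\to\infty$, and deduced that the Newlander–Nirenberg theorem fails there. He left open the case of Hilbert space, both for almost complex structures and for $\bar\partial$ (see also [PS08, §6]). Theorems 12 and 13 answer both questions. We know of no earlier infinite-dimensional Banach space on which the smooth theorem was proved.

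The proof of Theorem 9 starts from a flat connection with values in formal vector fields, as in [GK71], [Fe94] and [Ka99]. The usual recursion for this connection loses a derivative at each step. We choose a gauge in which that derivative is replaced by a Cauchy integral over the holomorphic discs of [NW63], trivializing along each disc as in [KM58]. Weights of Nagumo's type [Na42] then give convergence. The counterexamples rest on the fact that $\mathbb C^n$ contains more almost orthogonal vectors than there are monomials of a given degree. The condensation of these finite-dimensional examples, and the passage from $\bar\partial$ to almost complex structures, follow [Pa00].

Section 2 contains the positive result and Section 3 the negative ones. The two sections are independent, except for Definition 1 and Corollary 14.

We write $B_X(a,r)$ for an open ball in $X$ and $\mathcal B(X)$ for the bounded complex-linear operators on $X$. The unit disc is $\mathbb D$, and $\mathbb E$ denotes the mean over the circle $|\zeta|=1$. The Cauchy transform is
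$$Tg(\zeta)=\frac1\pi\int_{\mathbb D}\frac{g(\zeta')}{\zeta-\zeta'}\,dA(\zeta').$$
For bounded $g$, the function $Tg$ is continuous on $\mathbb C$, is bounded by $2\sup\|g\|$, and satisfies $\bar\partial Tg=g$ in $\mathbb D$. It is holomorphic outside $\overline{\mathbb D}$ and vanishes at infinity. Forms with values in a complex space are extended complex-linearly to complexified tangent vectors.

## 2. The case of $L^1$ spaces

**Definition 1.** An *almost complex structure* on a smooth real Banach manifold $M$ is a smooth bundle endomorphism $J$ of $TM$ with $J^2=-\mathrm{id}$. It is *torsion-free* if
$$J[Ja,b]+J[a,Jb]+[a,b]-[Ja,Jb]=0$$
for all local vector fields $a,b$. Equivalently, its $(-i)$-eigenbundle in $TM\otimes\mathbb C$ is involutive.

A *$J$-chart* is a $\mathcal C^1$ diffeomorphism $\Theta$ from an open subset of $M$ onto an open subset of a complex Banach space, with $d\Theta\circ J=i\,d\Theta$. Any two $J$-charts differ by a holomorphic map. We call $J$ *integrable* if $M$ is covered by smooth $J$-charts.

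The next lemma is the only place where $L^1$ is used.

**Lemma 2.** *Let $X\ne\{0\}$ be a complemented subspace of a complex space $L^1(\mu)$, with unit sphere $S$. There is a bounded linear map $\Lambda\colon\ell^\infty(S,X)\to\mathcal B(X)$ such that $\Lambda(A|_S)=A$ for all $A\in\mathcal B(X)$.*

*Proof.* Suppose first that $X=L^1(\mu)$. For a finite family $\mathcal E$ of disjoint sets of finite positive measure, put
$$\Lambda_{\mathcal E}(F)\xi=\sum_{E\in\mathcal E}\Big(\int_E\xi\,d\mu\Big)F\big(1_E/\mu(E)\big).$$
Then $\|\Lambda_{\mathcal E}\|\le1$, and $\Lambda_{\mathcal E}(A|_S)\xi\to A\xi$ as $\mathcal E$ is refined and enlarged. Take the weak$^*$ limit in $X^{**}$ along an ultrafilter finer than the order filter. Then apply a bounded projection of $X^{**}$ onto $X$, which exists for every $L^1$ space.

In general, let $\pi$ be a projection of $L^1(\mu)$ onto $X$. Extend $F$ by positive homogeneity and take $\pi\Lambda(F\circ\pi)|_X$. ∎

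**Notation 3.** Fix $X$ and $\Lambda$ as above, and an integer $k\ge10$. In this section $C$ denotes constants that depend only on $k$ and $\|\Lambda\|$.

(i) Let $\mathfrak g_m$ be the space of continuous $m$-homogeneous complex polynomials $X\to X$ in a variable $\xi$, with the supremum norm on the unit ball. Put $\mathfrak g=\prod_{m\ge0}\mathfrak g_m$. A subscript $m$ denotes the component of degree $m$, and a prime denotes the derivative in $\xi$. Cauchy's estimate gives $\|\phi'\|\le3m\|\phi\|$ on $\mathfrak g_m$. The bracket of $\mathfrak g$ is $[\phi,\psi]=\phi'\psi-\psi'\phi$.

Formal series $h=h_1+h_2+\cdots$ with $h_1$ invertible act on $\mathfrak g$ by $\mathrm{Ad}_h\phi=(h'\phi)\circ h^{-1}$. A $\mathfrak g$-valued 1-form $\omega$ has a covariant derivative, a curvature and gauge transforms:
$$\nabla=d+[\omega,\cdot],\qquad R=d\omega+\tfrac12[\omega,\omega],\qquad \omega^h=\mathrm{Ad}_h\omega-dh\circ h^{-1}.$$
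The curvature of $\omega^h$ is $\mathrm{Ad}_hR$.

(ii) For a bounded family $\phi=(\phi^y)_{y\in S}$ in $\mathfrak g_m$ and for $Y\in X$, define $\Lambda(\phi)Y\in\mathfrak g_m$ and $\Gamma(\phi)\in\mathfrak g_{m+1}$ by
$$(\Lambda(\phi)Y)(\xi)=\Lambda\big(y\mapsto\phi^y(\xi)\big)Y,\qquad \Gamma(\phi)(\xi)=\Lambda\big(y\mapsto\phi^y(\xi)\big)\xi .$$
Then $\|\Gamma\|\le\|\Lambda\|$. The product rule and Euler's identity give
$$\Gamma(\phi'Y)=\Gamma(\phi)'Y-\Lambda(\phi)Y,\qquad \Gamma(y\mapsto\psi'y)=m\psi\quad(\psi\in\mathfrak g_m).\tag{1}$$

(iii) Let $J$ be a torsion-free structure near $0\in X$ with $J_0=i$. Replace it by $x\mapsto J_{\varepsilon x}$, with $\varepsilon$ small, and put $\theta_x=\frac12(\mathrm{id}-iJ_x)$. This is an $X$-valued 1-form with $\theta J=i\theta$. For every fixed $N$ we have $\theta-\mathrm{id}=O(\varepsilon)$ in $\mathcal C^N(B_X(0,3))$.

We regard $\theta$ as a $\mathfrak g_0$-valued form on the convex set
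$$P=\{p=(s,x)\in\mathbb R\times X:\|x\|<s<1\},$$
and we write $r=1-s$. The bundle $TP\otimes\mathbb C$ is the sum of the $i$-eigenbundle of $J$, which $\theta$ identifies with $X$, and of $L=\operatorname{Ker}\theta$. Since $J$ is torsion-free, $d\theta$ vanishes on $L\times L$. For a 1-form $\alpha$, let $\alpha^\sharp$ be its composition with the projection onto $L$.

A form $\theta+\omega_1+\dots+\omega_n$ is *$n$-flat* if its curvature vanishes in degrees $<n$.

(iv) For $l\ge1$, let $\mathcal S^m_l$ be the Banach space of maps $F$, from $P$ to a given Banach space, with
$$|F|_{m,l}=\max_{0\le j\le l}\ \sup_P\ r^{m+j}\|D^jF\|<\infty.$$
Here $F$ is of class $\mathcal C^{l-1}$, and $\|D^lF\|$ means the local Lipschitz constant of $D^{l-1}F$. With this convention, a bounded family in $\mathcal S^m_l$ is the same as one $\ell^\infty$-valued element of $\mathcal S^m_l$.

For a small $\kappa>0$, to be fixed later, and for $\mathfrak g$-valued functions or forms, put
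$$\|\phi\|_l=\sup_m\,(m+1)^2\kappa^m|\phi_m|_{m,l}.$$
We have $\sum_{a+b=m}(a+1)^{-2}(b+1)^{-2}\le C(m+1)^{-2}$. Hence, for $l\le k$ and $n\ge 1$, the Leibniz rule gives
$$\big\|r[\phi,\psi]_{\le n}\big\|_l\le\frac{Cn}\kappa\|\phi\|_l\|\psi\|_l,\qquad \|\Gamma(\phi_m/r)\|_l\le C\kappa\sup_y\|\phi^y_m\|_l.\tag{2}$$

**Lemma 4.** *Let $n\ge1$ and let $\theta+\omega_1+\dots+\omega_{n-1}$ be $(n-1)$-flat, with components $\omega_m\in\mathcal S^m_l$ and $l\ge3$. Then there is $\omega_n\in\mathcal S^n_{l-1}$ such that the sum up to degree $n$ is $n$-flat. The form $\omega_n^\sharp$ is uniquely determined. Starting from $\theta$, any fixed number of components can be constructed so as to be $O(\varepsilon)$ in the norm $\|\cdot\|_k$.*

*Proof.* Put $\delta\alpha=-[\theta,\alpha]=\theta\wedge\partial_\xi\alpha$. If $R$ is the curvature of the given form, we must solve $\delta\omega_n=R_{n-1}$. The Bianchi identity gives $\delta R_{n-1}=0$.

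Let $\sigma$ be contraction with $\xi\in X\subset TP\otimes\mathbb C$. Consider $\mathfrak g_m$-valued forms with $j$ arguments in $X$ and the others in $L$. On such forms the Koszul identity reads $\delta\sigma+\sigma\delta=j+m$. The only possible component of $R_{n-1}$ with $j+m=0$ is $d\theta|_{L\times L}$, which is zero. So we obtain $\omega_n$ by applying $\sigma/(j+m)$ to each component of $R_{n-1}$. This formula gives the asserted bounds.

Finally, $\delta\omega_n(Y,Z)=-\omega_n(Y)'\theta(Z)$ for $Y\in L$, and this determines $\omega_n(Y)$. ∎

**Lemma 5.** *For small $\varepsilon$ there is a map $f(\zeta;x,w)\in X$, defined for $|\zeta|\le1$ and $\|x\|,\|w\|<1$, whose derivatives of order at most $k+3$ are bounded by $C$, with the following properties. For fixed $(x,w)$ we have $f^*\theta(\partial_{\bar\zeta})=0$, and $f^*\theta(\partial_\zeta)=w$ at $\zeta=0$. Moreover,*
$$\|f(\zeta;x,w)-x\|\le2|\zeta|\,\|w\|,\qquad f(e^{it}\zeta;x,w)=f(\zeta;x,e^{it}w).$$

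*Proof.* The operator $T$ is bounded from $\mathcal C^{k+2,1/2}(\overline{\mathbb D},X)$ to $\mathcal C^{k+3,1/2}(\overline{\mathbb D},X)$. This follows from the scalar case by composing with functionals. Put $T_0g=Tg-Tg(0)-\zeta\,\partial_\zeta Tg(0)$ and $\alpha=df-f^*\theta$, and consider the equation
$$f=x+\zeta w+\zeta\,\alpha(\partial_\zeta)(0)+T_0\big(\alpha(\partial_{\bar\zeta})\big).$$
On the unit ball about $x+\zeta w$ in $\mathcal C^{k+3,1/2}$, the last two terms are $O(\varepsilon)$, together with any fixed number of their derivatives with respect to $f$. The contraction principle gives a unique solution, with the asserted bounds on its derivatives. The equation implies the conditions on $f^*\theta$.

For $w=0$ the solution is the constant $x$. Hence $f-x-\zeta w$ is $O(\varepsilon\|w\|)$ in $\mathcal C^1$, and it vanishes at $\zeta=0$. The rotation rule follows from uniqueness. ∎

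**Notation 6.** Let $n\ge\kappa^{-2}$ and $\tau_n=1/(4n)$. Let $Q$ be the set of pairs $(\tau,p)$ with $p\in P$, $\tau=\rho e^{it}$ and $0<\rho\le\tau_n$. Forms on $P$ are also regarded as forms on $Q$. For $y\in S$ and $|\zeta|\le1$, define
$$\iota(\zeta,\tau,p)=\big(s+2r|\tau\zeta|,\ f(\zeta;x,r\tau y)\big)\in P.$$
We suppress $y$ from the notation, and all estimates are uniform in $y$.

Since $f-x$ vanishes for $w=0$, Lemma 5 shows that the following functions of $p$ have $\mathcal S^0_{k+1}$-norm at most $C\rho$:
$$(\iota-p)/r,\qquad \partial_{\bar\zeta}\iota/r\ \ (\zeta\ne0),\qquad \partial_t\iota/r,\qquad \rho\,\partial_\rho\iota/r.$$
Also $(1-\frac1{2n})r\le r\circ\iota\le r$. Therefore
$$\text{composition with $\iota$ has norm at most $C$ on $\mathcal S^m_l$, for $m\le n+4$ and $l\le k$.}\tag{3}$$

Let $\omega=\theta+\omega_1+\dots+\omega_{n+3}$, flat or not, with $\omega_m\in\mathcal S^m_l$ and $\|\omega_1\|_l\le\kappa^2$. Write
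$$\iota^*\omega=a\,d\zeta+b\,d\bar\zeta+\beta,$$
where $\beta$ is a form on $Q$ depending on $\zeta$. The vector $\partial_{\bar\zeta}\iota$ lies in $L$. So $b_0=0$, and $b$ depends only on $\omega^\sharp$.

Solve
$$h=\mathrm{id}+T(h'b)\tag{4}$$
in degrees $\le n+4$. In degree $m$, the unknown $h_m$ enters the right side only through $T(h_m'b_1)$, and $|b_1|_{0,l}\le C\kappa/n$. For small $\kappa$, a Neumann series therefore gives a unique solution, degree by degree, with $\|h_1-\mathrm{id}\|<1$ for all $\zeta\in\mathbb C$. Put
$$K=\mathrm{Ad}_h,\qquad \lambda=K(0)^{-1}\,\mathbb E(\bar\zeta K\beta),\qquad v=\frac{\lambda(\partial_t)}{ir\tau}.$$
Thus $\lambda$ is a $\mathfrak g$-valued 1-form on $Q$, and $v$ is a $\mathfrak g$-valued function on $Q$. We write $\lambda|_P$ for the restriction to a fixed value of $\tau$, and $\phi_+=\phi_1+\dots+\phi_n$.

**Lemma 7.** *Let $\kappa$ be small and $1\le l\le k$.*

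(a) *For $m\le n$, the components $\lambda_m$ and $v_m$ depend only on $\omega_1,\dots,\omega_m,\omega^\sharp_{m+1}$. For $m\ge3$ they are affine in the pair $(\omega_m,\omega_{m+1}^\sharp)$.*

(b) *If $\|\omega-\theta\|_l\le\eta\le\kappa^2$, then for each fixed $\tau$,*
$$\big\|\lambda_+|_P\big\|_l\le C\eta,\qquad \|v_+\|_l+\big\|\lambda_+(\partial_\rho)/r\big\|_l\le C\eta/\kappa .$$

*Proof.* In the disc, $\bar\partial h\circ h^{-1}=Kb$, so that $\bar\partial K=K\operatorname{ad}b$. Outside the disc $K$ is holomorphic, and $K(\infty)=1$. Hence
$$K=1+T(K\operatorname{ad}b),\qquad \mathbb E(\bar\zeta K)=0 .\tag{5}$$
The operator $\operatorname{ad}b_j$ raises degrees by $j-1\ge0$. A term containing two factors among $b_m,b_{m+1},\beta_m$ has degree at least $2m-2$. This proves (a).

For (b), the bounds in Notation 6 give $\|b/r\|_l\le C\rho\eta$. By (2), $\operatorname{ad}b$ has norm at most $C\eta/\kappa$ on series truncated at degree $n$. By (5), the same bound holds for $K-1$ and for $K(0)^{-1}-1$. Also by (5),
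$$\lambda|_P=K(0)^{-1}\,\mathbb E\big(\bar\zeta K(\beta|_P-\theta)\big).$$
By (3), $\beta|_P-\theta$ has norm at most $C\rho$ in degree $0$ and at most $C\eta$ in positive degrees. So $\|\lambda_+|_P\|_l\le C\eta+C\rho\eta/\kappa\le C\eta$.

For $Y=\partial_t$ or $Y=\rho\partial_\rho$, the function $\beta(Y)/(r\rho)$ has norm at most $C$ in degree $0$ and at most $C\eta$ in positive degrees. This gives the other two bounds. ∎

The first identity below expresses the derivative of $v$ by an integral that contains no derivative of $\omega$.

**Lemma 8.** *In Notation 6, assume that $\omega$ is $(n+3)$-flat and that $l\ge3$.*

(a) *We have $v_0=y$, and $\nabla(r\tau v)=\lambda$ on $Q$ in degrees $\le n$.*

(b) *Let $\gamma\in\mathcal S^n_4$ take values in $\mathfrak g_{n+1}$, and let $g=\mathrm{id}+\gamma$. In degrees $\le n$, the passage from $\omega$ to $\omega^g$ has only the following effect: it adds $\gamma'\theta$ to $\omega_n$, and it adds $\gamma'y$ to $v_n$.*

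*Proof.* (a) By (4), the form $(\iota^*\omega)^h$ has no $d\bar\zeta$-component. Its $Q$-component is
$$\widehat\beta=K\beta-d_Qh\circ h^{-1}.$$
The curvature vanishes in degrees $\le n+2$. In these degrees $\widehat\beta$ is therefore flat on $Q$ for each $\zeta$, and it is holomorphic in $\zeta$ for $0<|\zeta|<1$. It is continuous on $\overline{\mathbb D}$, hence holomorphic at $0$ too. Since $\iota(0,\tau,p)=p$, we have $\widehat\beta(0)=\omega^{h(0)}$.

The term $d_Qh\circ h^{-1}$ is holomorphic and bounded outside the disc. Consequently
$$\partial_\zeta\widehat\beta(0)=\mathbb E(\bar\zeta\widehat\beta)=\mathbb E(\bar\zeta K\beta)=K(0)\lambda .$$
Differentiate the equation $d_Q\widehat\beta+\frac12[\widehat\beta,\widehat\beta]=0$ at $\zeta=0$ and apply $K(0)^{-1}$. This gives $\nabla\lambda=0$ in degrees $\le n+1$.

Rotating $\tau$ has the same effect on $\iota$ as rotating $\zeta$. By uniqueness in (4), the same holds for $h$. Hence rotation of $\tau$ by the angle $t$ multiplies $\lambda$ by $e^{it}$. Since $\omega(\partial_t)=0$ and $\nabla\lambda=0$, Cartan's formula yields $i\lambda=\nabla(\lambda(\partial_t))$. This is the asserted identity.

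In degree $0$ we have $\widehat\beta(\partial_t)=i\zeta\,h_1\,f^*\theta(\partial_\zeta)$. Dividing by $\zeta$ and letting $\zeta\to0$ gives $\lambda_0(\partial_t)=ir\tau y$.

(b) The assertion about $\omega$ is immediate from the definition of $\omega^g$. Mark the objects attached to $\omega^g$ with a tilde. Since $\theta(\partial_{\bar\zeta}\iota)=0$, we have $\tilde b=b$ in degrees $\le n$, and hence $\tilde h=h$ in these degrees. Thus
$$c=\tilde h\circ g(\iota)\circ h^{-1}$$
equals the identity in degrees $\le n$.

The form $\widehat\beta$ attached to $\omega^g$ is $\widehat\beta^{\,c}$, and this agrees with $\mathrm{Ad}_c\widehat\beta$ in degrees $\le n$. Evaluate on $\partial_t$, noting that $\widehat\beta(\partial_t)=0$ at $\zeta=0$. Divide by $\zeta$ and let $\zeta\to0$. We get $\tilde K(0)\tilde v=\mathrm{Ad}_{c(0)}K(0)v$, that is, $\tilde v=\mathrm{Ad}_gv$ in degrees $\le n$. Since $v_0=y$, the claim follows. ∎

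We can now prove the first main result.

**Theorem 9.** *Let $M$ be a smooth real Banach manifold whose model space is isomorphic to a complemented subspace of an $L^1$ space. A smooth almost complex structure $J$ on $M$ is integrable if and only if it is torsion-free.*

*Proof.* Necessity is clear. We prove sufficiency in five stages.

1° Fix a point of $M$ and an integer $k\ge10$. The tangent space, with the complex structure given by $J$, is isomorphic to the $i$-eigenspace of $J$ in its complexification. It is therefore complemented in a complex $L^1$ space, and we are in the situation of Notation 3. We choose $\kappa$ small, depending only on $k$ and $\|\Lambda\|$. Then we put $\eta=\kappa^2$ and fix $n_0\ge\kappa^{-2}$. The parameter $\varepsilon$ is chosen last.

Call an $n$-flat form $\theta+\omega_1+\dots+\omega_n$ *normalized* if
$$\Gamma(v_n)=0\quad\text{at }\tau=\tau_{n+1}.$$
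Here $v_n$ is computed from an $(n+3)$-flat extension. By Lemmas 4 and 7(a), the choice of extension does not matter. By Lemma 8(b) and (1), we can normalize an $n$-flat form by the gauge transformation $\mathrm{id}+\gamma$ with
$$\gamma=-\frac1{n+1}\,\Gamma(v_n)\big|_{\tau=\tau_{n+1}}.\tag{6}$$
This changes neither $\omega_m$ nor $v_m$ for $m<n$.

We shall construct $\omega_1,\omega_2,\dots$ with $\|\omega_m\|_k\le\eta$, such that the partial sum of every order $n\ge n_0$ is $n$-flat and normalized.

To begin, Lemma 4 gives an $(n_0+3)$-flat form with $\|\omega-\theta\|_k=O(\varepsilon)$. By Lemma 7(b), the correction $\gamma'\theta$ given by (6) for $n=n_0$ is also $O(\varepsilon)$ in this norm. For small $\varepsilon$ we thus obtain $\omega_1,\dots,\omega_{n_0}$.

2° Let $n>n_0$, and suppose that $\omega_1,\dots,\omega_{n-1}$ have been constructed. Lemma 4 gives an $(n+3)$-flat extension with components in $\mathcal S^m_{k-4}$. By both parts of Lemma 7, $v_n$ lies in $\mathcal S^n_{k-4}$, uniformly in $y$. Apply (6) and truncate at degree $n+3$. We get an $(n+3)$-flat extension with components in $\mathcal S^m_{k-5}$ and with
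$$\Gamma(v_{m-1})=0\quad\text{at }\tau=\tau_m,\qquad m=n,\ n+1.\tag{7}$$
It remains to prove that $\omega_n\in\mathcal S^n_k$ and $\|\omega_n\|_k\le\eta$.

3° For $m=n$ or $m=n+1$, restrict Lemma 8(a) to $\tau=\tau_m$ and take degree $m-1$. This gives
$$dv_{m-1}+\omega_m'y-v_m'\theta=\frac{4m}r\lambda_{m-1}|_P+\frac{v_{m-1}}r\,ds-\sum_{j=1}^{m-1}[\omega_j,v_{m-j}].\tag{8}$$
Let $U_m$ be the result of applying $\frac1m\Gamma$ to the right side of (8). By (7), $\Gamma(dv_{m-1})=d\,\Gamma(v_{m-1})=0$.

For $m=n+1$, restrict (8) to $L$, where $\theta$ vanishes, and apply $\Gamma$. By (1) we get $\omega_{n+1}^\sharp=U_{n+1}^\sharp$.

For $m=n$, (1) gives
$$\omega_n=U_n+\frac1n\big(\Gamma(v_n)'\theta-\Lambda(v_n)\theta\big),$$
where $v_n$ is taken at $\tau_n$. For positive $\tau=\rho$, Lemma 8(a) says that $\partial_\rho(r\rho v)=\lambda(\partial_\rho)$. Hence
$$v_n|_{\tau_n}-v_n|_{\tau_{n+1}}=z_n,\qquad\text{where}\quad z_n=\int_{\tau_{n+1}}^{\tau_n}\Big(\frac{\lambda_n(\partial_\rho)}r-v_n\Big)\frac{d\rho}\rho .$$
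By (7), $\Gamma(v_n)=\Gamma(z_n)$ at $\tau_n$. Define
$$V_n=\frac1n\big(\Gamma(z_n)'\theta-\Lambda(v_n)\theta\big),$$
with $z_n$ given by the integral. We have proved that
$$(\omega_n,\omega_{n+1}^\sharp)=(U_n+V_n,\ U_{n+1}^\sharp).\tag{9}$$

4° The expressions on the right of (9) make sense without flatness. For any pair of forms $\alpha=(\alpha_n,\alpha_{n+1})\in\mathcal S^n_l\times\mathcal S^{n+1}_l$, let $\Xi(\alpha)$ be the right side of (9) computed for
$$\theta+\omega_1+\dots+\omega_{n-1}+\alpha_n+\alpha_{n+1}.$$
By Lemma 7(a), $\Xi$ is affine, and (9) says that $(\omega_n,\omega_{n+1}^\sharp)$ is a fixed point of $\Xi$.

Let $l=1$ or $l=k$, and suppose that $\|\alpha\|_l\le\eta$. Lemma 7(b) and (2) give, for $m=n,n+1$,
$$\|U_m\|_l\le\frac{C\kappa}m\Big(m\eta+\frac\eta\kappa+\frac m\kappa\cdot\eta\cdot\frac\eta\kappa\Big)\le C\kappa\eta .$$
Since $\log(\tau_n/\tau_{n+1})\le1/n$, we also have $\|z_n\|_l\le C\eta/(n\kappa)$. Hence
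$$\|V_n\|_l\le\frac{C\eta}{n\kappa}\le C\kappa\eta .$$

Choose $\kappa$ so small that $\Xi$ maps the ball of radius $\eta$ into the ball of radius $\eta/2$, for both values of $l$. The linear part of $\Xi$ is $\alpha\mapsto\frac12(\Xi(\alpha)-\Xi(-\alpha))$, so it has norm at most $1/2$. Thus $\Xi$ has exactly one fixed point for $l=1$, and it has a fixed point with $\|\alpha\|_k\le\eta$. Both must equal $(\omega_n,\omega^\sharp_{n+1})$. This completes the induction.

5° Restrict to $s=1/2$. The bound $\|\omega_m\|_k\le\eta$ shows that $\omega=\theta+\sum_{m\ge1}\omega_m$ converges for $\|x\|<1/2$ and $\|\xi\|<\kappa/2$. The sum is of class $\mathcal C^{k-1}$, is holomorphic in $\xi$, and has zero curvature. Zero curvature means that the subbundle
$$\{(Y,-\omega_x(Y)(\xi)):Y\in X\}$$
of the tangent bundle of $(x,\xi)$-space is involutive.

By the Frobenius theorem [La01, Chapter VI], this subbundle has a local first integral $u(x,\xi)\in X$ with $u(0,\xi)=\xi$. It is obtained by solving an ordinary differential equation along the segment from $x$ to $0$. So $u$ is of class $\mathcal C^{k-1}$ and is holomorphic in $\xi$. The map $\Theta(x)=u(x,0)$ satisfies
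$$d\Theta_x=\partial_\xi u(x,0)\,\theta_x,\qquad d\Theta_0=\mathrm{id}.$$
Since $\partial_\xi u$ is complex-linear, $\Theta$ is a $J$-chart of class $\mathcal C^{k-1}$ near $0$.

Such a chart exists near every point of $M$ and for every $k$. Any two $J$-charts differ by a holomorphic map, so all of them are smooth. ∎

## 3. The case of Hilbert spaces and other classical spaces

In this section $\mathbb C^n$ carries the Euclidean norm $|\cdot|$, and $z\cdot y=\sum z_jy_j$.

**Definition 10.** A complex Banach space $X$ has *property* (F) if there is a constant $c$ such that for every $n$ there are operators $A\colon\mathbb C^n\to X$ and $B\colon X\to\mathbb C^n$ with
$$BA=\mathrm{id},\qquad\|B\|\le1,\qquad\|Az\|\le c\sqrt n\max_j|z_j|.$$

Given a sequence $W=(W_k)_{k\ge0}$ of positive numbers, a smooth map $F$ belongs to the *Denjoy–Carleman class* $\mathcal C^W$ if each point has a neighborhood on which $\|D^kF\|\le H^{k+1}k!\,W_k$ for some $H$ and all $k$.

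Property (F) holds if $X$ contains uniformly complemented, uniformly isomorphic copies of the spaces $\ell^2_n$. This covers infinite-dimensional Hilbert spaces and, by Khintchine's inequality, infinite-dimensional $L^p$ spaces with $1<p<\infty$. It also holds if $X$ contains the spaces $\ell^\infty_n$ uniformly, since these are injective. This covers $c_0$ and all infinite-dimensional $C^*$-algebras, in particular $L^\infty$ and $C(K)$.

**Lemma 11.** *There is an absolute constant $C_0\ge1$ with the following property. Let $p\ge2$ be an integer, let $R\ge1$, and let $0<\delta\le(2C_0)^{-2}$. Then there exist an integer $n$, a function $u$ on $\mathbb C^n$ that is entire in $(z,\bar z)$, and a complex measure $\nu$ of total variation at most $1$ on the polydisc*
$$\Delta=\{z:\max_j|z_j|\le\delta^{1/4}n^{-1/2}\},$$
*such that:*

(i) *$\|D^k\bar\partial u(z)\|\le R^2C_0^p\,\delta^{p-3}(6/\delta)^k\,k!$ for $|z|\le R$ and all $k\ge0$;*

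(ii) *$\int g\,d\nu=0$ for every function $g$ holomorphic near $\Delta$;*

(iii) *$\big|\int u(a+z)\,d\nu(z)\big|\ge\frac12\delta^{p/4}$ for $|a|\le R$.*

*Proof.* Here $C$ denotes absolute constants. The symbols $O$ and $o$ refer to $n\to\infty$, with $p,R,\delta$ fixed.

1° Put $q=4p$ and
$$\chi(s)=\frac1{q!}\int_0^s\sigma^qe^{-\sigma}\,d\sigma,\qquad \phi(t)=t^p\chi\big(q|t|^2/\delta^2\big)\quad(t\in\mathbb C).$$
For $s\ge0$ we have $0\le1-\chi(s)\le2^{q+1}e^{-s/2}$. Therefore
$$|\phi(t)-t^p|\le(C\delta)^p\quad\text{on }\mathbb C.\tag{10}$$
Also $\phi$ vanishes at $0$ to order at least $2q$. Next, $\partial\phi/\partial\bar t=\psi(t,\bar t)$, where
$$\psi(t,t')=\frac{q\,t^{p+1}}{\delta^2\,q!}\Big(\frac{qtt'}{\delta^2}\Big)^q\exp\Big(-\frac{qtt'}{\delta^2}\Big).$$
Suppose that $|t-\overline{t'}|\le\delta$, and put $\sigma=\max(|t|,|t'|)/\delta$. Then $\operatorname{Re}tt'\ge\delta^2(\sigma^2-1)/2$. Using $q^q\le e^qq!$, we get
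$$|\psi(t,t')|\le qe^q\delta^{p-1}\sigma^{2q+p+1}e^{-q(\sigma^2-1)/2}\le C^p\delta^{p-1}\min(1,\sigma^{2q}).\tag{11}$$

2° Put $N=n^p+1$ and $\eta=n^{-1/3}$. For large $n$ there are vectors $y_1,\dots,y_N\in\{\pm n^{-1/2}\}^n$ with
$$|y_j\cdot y_l|\le\eta\qquad(j\ne l).$$
Indeed, for random signs each of these inequalities fails with probability at most $2\exp(-n^{1/3}/2)$, by Hoeffding's inequality.

For $|z|\le2R$, put $I(z)=\{j:|z\cdot y_j|\ge4R\sqrt\eta\}$. Any family of at most $1+1/\eta$ of the vectors $y_j$ has a Gram matrix of norm at most $2$. Over such a family, $\sum|z\cdot y_j|^2\le8R^2$. If the family is indexed by a subset of $I(z)$, it therefore has at most $1/(2\eta)$ members. It follows that
$$\#I(z)\le\frac1{2\eta},\qquad\sum_{j\in I(z)}|z\cdot y_j|^2\le8R^2.$$
Since $N\eta^q\to0$, we conclude that for large $n$ and all $|z|\le 2R$,
$$\sum_{j=1}^N\min\big(1,|z\cdot y_j/\delta|^{2q}\big)\le9R^2\delta^{-2}.\tag{12}$$

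3° The $p$-homogeneous polynomials on $\mathbb C^n$ form a space of dimension less than $N$. So there are numbers $c_j$ with $\sum|c_j|=1$ such that $\sum c_jg(y_j)=0$ for all such polynomials $g$. Choose $\epsilon_j$ with $|\epsilon_j|=1$ and $\epsilon_jc_j=|c_j|$. With $\rho=\delta^{1/4}$, define
$$u(z)=\sum_j\epsilon_j\,\phi(z\cdot y_j),\qquad\int g\,d\nu=\sum_jc_j\,\mathbb E\big(\bar\zeta^p g(\rho\zeta y_j)\big).$$
For holomorphic $g$, the mean extracts the homogeneous Taylor term of degree $p$. This proves (ii).

The form $\bar\partial u$ is the restriction to $z'=\bar z$ of the entire form-valued function
$$\sum_j\epsilon_j\,\psi(z\cdot y_j,\,z'\cdot y_j)\;y_j\cdot d\bar z .$$
Let $|z_0|\le R$. By (11) and (12), this function is bounded by $18R^2C^p\delta^{p-3}$ on the set where $|z-z_0|\le\delta/2$ and $|z'-\bar z_0|\le\delta/2$. Cauchy's estimates for multilinear derivatives, with $k^k\le e^kk!$, give (i).

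4° Fix $|a|\le R$ and an index $l$. Then
$$\mathbb E\big(\bar\zeta^pu(a+\rho\zeta y_l)\big)=\sum_j\epsilon_j\,\mathbb E\big(\bar\zeta^p\phi(a\cdot y_j+\rho\zeta\,y_l\cdot y_j)\big).$$
We divide the terms into three groups.

- By (10), the term $j=l$ differs from $\epsilon_l\rho^p$ by at most $(C\delta)^p$.
- Each term with $j\ne l$ and $j\in I(a)$ is $O(\eta^2)$. This follows from Taylor's formula, because for $p\ge2$ the mean annihilates the affine part. These terms add up to $O(\eta)$.
- The remaining terms add up to $O(N\eta^q)=o(1)$, because $\phi$ vanishes to order $2q$.

These bounds are uniform in $a$ and $l$. Multiplying by $c_l$ and summing, we get for large $n$
$$\Big|\int u(a+z)\,d\nu(z)-\rho^p\Big|\le2(C_0\delta)^p\le\tfrac12\rho^p .$$
This is (iii). ∎

**Theorem 12.** *Let $X$ have property (F), and let $W_k^{1/k}\to\infty$. There is a $\bar\partial$-closed $(0,1)$-form $f$ on $X$, of class $\mathcal C^W$, such that the equation $\bar\partial v=f$ has no $\mathcal C^1$ solution on any nonempty open set.*

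*Proof.* 1° Fix $\delta_j\to0$ with $0<\delta_j\le(2C_0)^{-2}$. We choose integers $p_j$ inductively. Lemma 11, applied to $(p_j,j,\delta_j)$, gives $n_j,u_j,\nu_j,\Delta_j$. Let $A_j,B_j$ be the operators of Definition 10 for $n=n_j$, and put
$$g_j=\delta_j^{-p_j/2}\,u_j\circ B_j,\qquad f_j=\bar\partial g_j .$$

On a polydisc in $\mathbb C^n$, a bounded $\bar\partial$-closed $(0,1)$-form has a continuous primitive, bounded on each compact subset by a constant times the supremum of the form [Le99, Lemma 3.1]. Together with Lemma 11(ii), this gives a constant $E_j>0$ such that
$$\Big|\int w\,d\nu_j\Big|\le E_j\sup_{2\Delta_j}|\bar\partial w|\tag{13}$$
for every function $w$ of class $\mathcal C^1$ near $2\Delta_j$.

By Lemma 11(i), for $\|x\|\le j$ we have
$$\|D^kf_j(x)\|\le j^2\delta_j^{-3}\,2^{-p_j}(6/\delta_j)^k\,k!\,.$$
The hypothesis on $W$ gives $\sup_k(6/\delta_j)^k/W_k<\infty$. Hence we can take $p_j$ so large that the following three conditions hold:
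$$\|D^kf_j(x)\|\le2^{-j}k!\,W_k\qquad(\|x\|\le j,\ k\ge0),\tag{14}$$
$$E_l\,\|A_l\|\,\|f_j(x)\|\le2^{-j}\qquad(\|x\|\le j,\ l<j),\tag{15}$$
$$\tfrac12\delta_j^{-p_j/4}\ge j+\sup_{\|x\|\le j}|g_1+\dots+g_{j-1}|.\tag{16}$$
Each $f_j$ is real analytic. By (14), $f=\sum f_j$ is a $\bar\partial$-closed form of class $\mathcal C^W$ on $X$.

2° Suppose that $\bar\partial v=f$ near a point $a$. After shrinking, we may assume $|v|\le H$ on a ball $V$ about $a$. The set $A_j(2\Delta_j)$ lies within distance $2c\delta_j^{1/4}$ of the origin. So for large $j$ we have $a+A_j(2\Delta_j)\subset V\cap B_X(0,j)$. Apply (13) to
$$w(z)=(v-g_1-\dots-g_j)(a+A_jz).$$
By (15), we get $|\int w\,d\nu_j|\le1$.

On the other hand, $g_j(a+A_jz)=\delta_j^{-p_j/2}u_j(B_ja+z)$. Lemma 11(iii) and (16) therefore give $|\int w\,d\nu_j|\ge j-H$. For large $j$ this is a contradiction. ∎

**Theorem 13.** *Let $X$ have property (F), for instance let $X$ be an infinite-dimensional Hilbert space, and let $W_k^{1/k}\to\infty$. There is a torsion-free almost complex structure $J$ on $X$, of class $\mathcal C^W$, that admits no $J$-chart on any nonempty open set.*

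*Proof.* Write $X=X_0\oplus\mathbb C$. We first check that the hyperplane $X_0$ has property (F). Take $A,B$ in dimension $2n$. In each of $n$ disjoint coordinate planes choose a vector $u_j$ with $Au_j\in X_0$, having one coordinate equal to $1$ and the other of modulus at most $1$. Then use the map $z\mapsto A\sum z_ju_j$ together with the $n$ selected coordinates of $B$.

Let $f$ be the form given by Theorem 12 on $X_0$. We use Patyi's construction [Pa00, §3]. At the point $(x,t)\in X_0\oplus\mathbb C$, put
$$J(Y,Z)=\big(iY,\ iZ-2if(x)Y\big).$$
Since $f(x)$ is conjugate-linear, $J^2=-\mathrm{id}$, and $J$ is of class $\mathcal C^W$. Its $(-i)$-eigenbundle is the common kernel of $dx$ and $dt-f$. This bundle is involutive because $\bar\partial f=0$.

Suppose that there is a $J$-chart near some point. Composing it with a suitable linear functional gives a $\mathcal C^1$ function $F$ with
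$$dF=\alpha\,dx+F_t\,(dt-f),$$
where $\alpha$ is complex-linear and $F_t\ne0$. By the implicit function theorem, a level set of $F$ is locally a graph $t=v(x)$. Then $dv=f-\alpha/F_t$, so $\bar\partial v=f$. This contradicts Theorem 12. ∎

**Corollary 14.** *Let $X$ be an infinite-dimensional complex space $L^p(\mu)$, with $1\le p\le\infty$.*

(a) *Every smooth torsion-free almost complex structure on a manifold modelled on $X$ is integrable if and only if $p=1$.*

(b) *Let $W$ be logarithmically convex. Every torsion-free almost complex structure of class $\mathcal C^W$ on an open subset of $X$ is integrable if and only if $p=1$ or $\sup_{k\ge1}W_k^{1/k}<\infty$.*

*Proof.* For $p=1$, apply Theorem 9. For $p>1$, the space $X$ has property (F), and Theorem 13 gives (a).

For (b), note that $(W_k/W_0)^{1/k}$ is nondecreasing. If it is unbounded and $p>1$, Theorem 13 applies. If it is bounded, maps of class $\mathcal C^W$ are real analytic, and real analytic torsion-free structures are integrable by [Be05, Theorem 7]. ∎

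These results do not classify all Banach spaces. The smooth problem remains open here for spaces that are not complemented in an $L^1$ space and do not have property (F).
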